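\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[The Wulff construction for the random field Ising model]{The Wulff construction for the random field Ising model in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

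\begin{abstract}
We determine the cost of phase coexistence in the Gaussian random field Ising model on $\Z^d$, $d\ge3$. At every temperature and every field strength, for almost every field, the probability of a macroscopic droplet is governed by a deterministic anisotropic perimeter. At low temperature and weak field we prove a full quenched large deviation principle of surface order and show that the optimal droplet is the Wulff crystal. The proof adapts the stochastic homogenization of degenerate functionals with linear growth, gluing probability measures instead of functions.
\end{abstract}

\maketitle

\section{Introduction}

If the low-temperature Ising model is placed in a large box with plus boundary conditions, and its magnetization is forced below the equilibrium value, then a droplet of the minus phase appears. Its shape minimises an anisotropic perimeter under a volume constraint. This is the \emph{Wulff construction}. It was justified in the plane by Dobrushin, Koteck\'y and Shlosman \cite{DKS}, and for $d\ge3$ by Bodineau \cite{Bo} and by Cerf and Pisztora \cite{CP}; see also the survey \cite{BIV}. Wouts \cite{Wo} extended it to random ferromagnetic couplings.

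The other basic type of disorder is a random external field. The \emph{random field Ising model} has the formal Hamiltonian
\begin{equation}\label{eq:H}
H(\sigma)=-\sum_{\{x,y\}}\sigma_x\sigma_y-\e\sum_x h_x\sigma_x,
\end{equation}
where the $h_x$ are independent standard Gaussian variables. For $d=2$ any $\e>0$ destroys the phase transition \cite{AW}. For $d\ge3$ two phases survive when $\e$ is small. This was proven by Imbrie \cite{Im} at zero temperature and by Bricmont and Kupiainen \cite{BK} at low temperature. Ding and Zhuang \cite{DZ} found a short proof, and Ding, Liu and Xia \cite{DLX} reached all temperatures below the critical one.

These results produce the two phases but do not describe their coexistence. To the best of our knowledge, the Wulff construction for \eqref{eq:H} has remained open for every fixed $\e>0$. The closest result we know is due to Dirr and Orlandi \cite{DO}. They compute the energy of a droplet for a Ginzburg--Landau functional, without thermal fluctuations and with a random field whose strength vanishes in the sharp-interface limit.

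The proofs in \cite{Bo,CP,Wo} use the random-cluster representation. There an interface is a decreasing event, whose probability can be estimated box by box, uniformly in the boundary condition. A field of both signs destroys the monotonicity of that representation, and it breaks the spin-flip symmetry of each sample.

We follow instead the scheme by which Ruf and Zeppieri \cite{RZ} homogenize random functionals with degenerate linear growth. Their weights are unbounded, so the error made in gluing two competitors has no pointwise bound. Their idea is that a bound \emph{in the mean} is enough. One truncates the competitors, glues them across the best of many layers, and controls the error by the ergodic theorem. This fundamental estimate connects an arbitrary sequence to a subadditive cell problem, and the blow-up method of Fonseca and M\"uller \cite{FM2} then identifies the limit.

In the present paper we carry out this scheme for Gibbs measures. Let $\mu_N$ be the plus measure in $N\Omega\cap\Z^d$, at inverse temperature $\beta$, and let $\M_N$ be the local magnetization profile. In Theorem \ref{thm:cost} we prove that, for \emph{all} $\beta>0$ and $\e\ge0$ and almost every field,
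\begin{equation}\label{eq:intro}
\mu_N\big(\M_N\approx m^*(1-2\chi_E)\big)=\exp\Big(-\beta N^{d-1}\Big[\int_{\partial^*E}\tau(n_E)\,d\Hd+o(1)\Big]\Big).
\end{equation}
Here $m^*$ is the spontaneous magnetization and $\tau$ is a deterministic surface tension. In Theorem \ref{thm:wulff} we take $\beta$ large and $\e$ small, both independent of $N$. We show that $\tau$ is then a norm, that no other profile has finite cost, and that the optimal droplet is the Wulff crystal of $\tau$.

The main new step is a fundamental estimate for probability measures (Lemma \ref{l:fund}). The role of truncation is played by stochastic domination. A measure of surface-order entropy is almost dominated by the plus phase, so if it has the magnetization of that phase, then the two can be coupled to agree at most sites. We choose a layer on which the mean number of disagreements is small and exchange the boundary conditions there.

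No theorem of \cite{RZ} is applied directly, and several other ingredients are borrowed. Averaging over layers goes back to De Giorgi, and appears in phase coexistence as the minimal section argument \cite{BIV}. Our cell energy is the mean of the finite-volume surface tension that Aizenman, Harel and Peled \cite{AP,AHP} used in two dimensions. The coupling in Lemma \ref{l:coupling} is a monotone version of Marton's \cite{Mar}. The Peierls estimate of Section \ref{s:wulff} extends to families of contours the field-flipping argument of \cite{DZ} and the coarse graining of \cite{Ch,FFS}.

\medskip

\noindent\textbf{Structure of the paper.} Section \ref{s:prelim} collects the tools, and Section \ref{s:results} contains the statements. The surface tension is constructed in Section \ref{s:tau}. Formula \eqref{eq:intro} is proven in Section \ref{s:cost}, through Propositions \ref{p:lower} and \ref{p:upper}. Section \ref{s:wulff} deals with compactness and the Wulff construction. A counting lemma is deferred to the Appendix.

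\section{Notation and preliminaries}\label{s:prelim}

\subsection{General notation}
Throughout, $d\ge3$, and $\Omega\subset\R^d$ is a non-empty bounded open convex set. The constants $C,c>0$ depend only on $d$. A \emph{box} is a rectangular parallelepiped of any orientation. Edges and paths in $\Z^d$ are nearest-neighbour ones, and $\partial G$ is the set of edges with exactly one endpoint in $G\subset\Z^d$.

For a spin configuration $\sigma$, we write $\bar\sigma_D$ for its average over $D$, and $\{\sigma_D=\pm\}$ for the event that all spins in $D$ equal $\pm1$. The integral of $f$ with respect to $\mu$ is $\mu(f)$, and $\Ent(\nu|\mu)$ is the relative entropy. The symbols $\P$ and $\E$ refer to the field $h$. \emph{With high probability} (w.h.p.) means with $\P$-probability tending to one as $N\to\infty$.

\subsection{Sets of finite perimeter}
Perimeters are taken in $\R^d$. We denote by $\partial^*E$ the reduced boundary of $E$ and by $n_E$ its outer normal. For a seminorm $\tau$ on $\R^d$ we set
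\begin{equation}\label{eq:F}
\F(E):=\int_{\partial^*E}\tau(n_E)\,d\Hd .
\end{equation}
We use the following classical facts \cite[Chapters 12, 13, 15, 20]{Mag}.
\begin{itemize}
\item[(P1)] The sets $E\subset\Omega$ with $\Per(E)\le a$ form a compact family in $L^1$, and $\F$ is $L^1$-lower semicontinuous. Intersecting with a convex set does not increase the perimeter.
\item[(P2)] Every $E\subset\Omega$ of finite perimeter is the $L^1$-limit of polyhedral sets $P_k\subset\subset\Omega$ with $\F(P_k)\to\F(E)$. (Shrink $E$ towards a point of $\Omega$, approximate it in perimeter, and apply Reshetnyak's continuity theorem.)
\item[(P3)] Let $\tau$ be a norm, and let $W_v$ be the dilate of volume $v$ of $\{y: y\cdot n\le\tau(n)\text{ for all }n\}$. Then $\F(E)\ge\F(W_{|E|})$, with equality only for translates of $W_{|E|}$, up to null sets \cite{FM1}.
\end{itemize}

\begin{lemma}[Covering]\label{l:cover}
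Let $E\subset\Omega$ have finite perimeter and let $\delta\in(0,1/16)$. There are finitely many disjoint closed cubes $Q_i$, with centres $x_i\in\partial^*E$, side lengths $r_i$, and a face orthogonal to $n_i:=n_E(x_i)$, such that
\begin{gather*}
\big|(E\cap Q_i)\triangle\{y\in Q_i:(y-x_i)\cdot n_i<0\}\big|\le\delta^2r_i^d,\\
\{y\in Q_i:(y-x_i)\cdot n_i\le-\delta r_i\}\subset\Omega,\\
\sum_i r_i^{d-1}\le2\Per(E),\qquad \sum_i\tau(n_i)r_i^{d-1}\ge\F(E)-\delta .
\end{gather*}
\end{lemma}

\begin{proof}
Let $x\in\partial^*E$ and let $Q$ be such a cube, centred at $x$, of side $r\to0$. By De Giorgi's blow-up theorem the first property holds for small $r$. Moreover, the integrals of $1$ and of $\tau(n_E)$ over $\partial^*E\cap Q$ equal $(1+o(1))r^{d-1}$ and $(\tau(n_E(x))+o(1))r^{d-1}$.

The open convex sets $(\Omega-x)/r$ increase to a convex cone. Since $E\subset\Omega$, this cone contains the half-space $\{y\cdot n_E(x)<0\}$. By compactness, the second property also holds for small $r$.

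By Morse's covering theorem \cite[Chapter 1]{FL}, countably many disjoint cubes of this kind, as small as we require, cover $\Hd$-almost all of $\partial^*E$. We keep a sufficiently large finite subfamily.
\end{proof}

\subsection{Gibbs measures}
Fix $\beta>0$ and $\e\ge0$. For finite $D\subset\Z^d$, let $\mu_D^\omega$ be the probability measure on configurations equal to $\omega$ off $D$, with weights $e^{-\beta H}$. Here the sums in \eqref{eq:H} run over the edges meeting $D$ and the sites of $D$. The constant boundary conditions give $\mu_D^\pm$. The free measure $\mu_V$ on $\{\pm1\}^V$ is defined by keeping only the edges contained in $V$. The following properties are standard \cite[Chapter 3]{FV}.
\begin{itemize}
\item[(G1)] Given the spins off $D'\subset D$, the conditional law is $\mu_{D'}^\sigma$. It factorises over mutually non-adjacent parts of $D'$.
\item[(G2)] By the FKG inequality, all these measures and their conditional laws are stochastically increasing in the prescribed spins. In particular, under $\mu_D^\omega$, the law of $\sigma_{D'}$ given any event determined off $D'\subset D$ lies between $\mu_{D'}^-$ and $\mu_{D'}^+$.
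\item[(G3)] Replacing $(h,\omega,\sigma)$ by $(-h,-\omega,-\sigma)$ preserves the weights and the law of $h$.
\end{itemize}
If $f$ depends on $q$ of the variables $h_x$ and is $\kappa$-Lipschitz in each of them, then \cite[Theorem 5.6]{BLM}
\begin{equation}\label{eq:conc}
\P(|f-\E f|\ge t)\le2\exp\big(-t^2/(2\kappa^2q)\big).
\end{equation}

\begin{lemma}[Self-averaging]\label{l:self}
Let $D_N$, $\omega_N$ and the non-empty events $\mathcal E_N$ be deterministic, with $|D_N|=O(N^d)$. Set $f_N:=N^{1-d}\log\mu_{D_N}^{\omega_N}(\mathcal E_N)$. Then $f_N-\E f_N\to0$ almost surely.
\end{lemma}

\begin{proof}
The function $f_N$ is $2\beta\e N^{1-d}$-Lipschitz in each $h_x$. By \eqref{eq:conc}, a deviation of fixed size has probability exponentially small in $N^{d-2}$. This is summable because $d\ge3$.
\end{proof}

\section{Setting of the problem and statement of the main results}\label{s:results}

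Set $\Lambda_N:=N\Omega\cap\Z^d$ and $\mu_N:=\mu_{\Lambda_N}^+$. The spontaneous magnetization is
\[
m^*:=\inf_{D\ni0}\E\,\mu_D^+(\sigma_0)\in[0,1].
\]
Let $M:=\lfloor N^{1/(2d)}\rfloor$. A \emph{block} is a set $\Delta=Mz+\{0,\dots,M-1\}^d$ with $z\in\Z^d$. For $G\subset\Z^d$ we put $\widehat G:=\{y\in\R^d:\lfloor Ny\rfloor\in G\}$. The \emph{profile} $\M_N\in L^1(\Omega)$ is the function equal to $\bar\sigma_\Delta$ on $\widehat\Delta\cap\Omega$, for each block $\Delta$. The profile of a droplet $E$ is
\[
u_E:=m^*(1-2\chi_E).
\]

Next we introduce the cell problem. Let $A,B$ be disjoint subsets of a finite set $V\subset\Z^d$. Let $Z^{ab}$ be the free partition function in $V$, restricted to $\{\sigma_A=a,\ \sigma_B=b\}$, and set
\begin{equation}\label{eq:T}
T_V(A,B):=\beta^{-1}\,\E\log\big(Z^{--}/Z^{+-}\big).
\end{equation}
A \emph{cell} $\mathsf c$ with normal $n\in\mathbb S^{d-1}$ consists of a centre in $\R^d$, an orthonormal frame with last vector $n$, and two numbers $L\ge w\ge2d$, its length and width. In the associated coordinates $(y',y_d)$ we define
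\[
V_{\mathsf c}:=\{y\in\Z^d:|y'|_\infty<L/2,\ |y_d|<2w\},
\]
\[
A_{\mathsf c}:=V_{\mathsf c}\cap\{y_d\ge w\},\qquad B_{\mathsf c}:=V_{\mathsf c}\cap\{y_d\le-w\},\qquad t(\mathsf c):=L^{1-d}\,T_{V_{\mathsf c}}(A_{\mathsf c},B_{\mathsf c}).
\]

\begin{theorem}[Cost of a droplet]\label{thm:cost}
Let $d\ge3$, $\beta>0$ and $\e\ge0$.
\begin{enumerate}
\item[i.] (Existence of the surface tension) Let $\mathsf c_{N,\delta}$ be the cell centred at $0$, with a fixed frame and normal $n$, of length $N$ and width $\delta N$. Then
\[
\tau(n):=\lim_{\delta\to0}\limsup_{N\to\infty}t(\mathsf c_{N,\delta})=\lim_{\delta\to0}\liminf_{N\to\infty}t(\mathsf c_{N,\delta})
\]
exists and depends on the frame only through $n$.
\item[ii.] (Properties of the surface tension) The positively one-homogeneous extension of $\tau$ is a seminorm on $\R^d$.
\item[iii.] (Almost sure convergence) Let $\F$ be given by \eqref{eq:F}. For almost every $h$, and all sets $E\subset\Omega$ of finite perimeter,
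\[
\lim_{\rho\to0}\limsup_{N\to\infty}N^{1-d}\log\mu_N\big(\|\M_N-u_E\|_{L^1(\Omega)}<\rho\big)=-\beta\F(E).
\]
The same holds with $\liminf$ in place of $\limsup$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Wulff construction]\label{thm:wulff}
Let $d\ge3$. There are $\beta_0,\e_0>0$, depending only on $d$, such that for $\beta\ge\beta_0$ and $0\le\e\le\e_0$ we have $m^*>0$ and $\tau\ge1/2$ on $\mathbb S^{d-1}$. Moreover, the following holds for almost every $h$.
\begin{enumerate}
\item[i.] (Large deviations) Under $\mu_N$, the profiles $\M_N$ satisfy the large deviation principle in $L^1(\Omega)$ with speed $N^{d-1}$ and good rate function
\[
I(u):=\begin{cases}\beta\F(E)&\text{if $u=u_E$ with $E\subset\Omega$ of finite perimeter,}\\+\infty&\text{otherwise.}\end{cases}
\]
\item[ii.] (Shape of the droplet) Let $m\in(-m^*,m^*)$ and $v:=|\Omega|(m^*-m)/(2m^*)$. Assume that $\Omega$ contains a translate of the closed set $W_v$. Then
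\[
\lim_{N\to\infty}N^{1-d}\log\mu_N(\bar\sigma_{\Lambda_N}\le m)=-\beta\F(W_v).
\]
For every $\rho>0$ there is $\gamma>0$ such that, for all large $N$,
\[
\mu_N\Big(\inf_{y:\,y+W_v\subset\overline\Omega}\|\M_N-u_{y+W_v}\|_{L^1(\Omega)}\ge\rho\ \Big|\ \bar\sigma_{\Lambda_N}\le m\Big)\le e^{-\gamma N^{d-1}}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Scope of the results]
\leavevmode
\begin{itemize}
\item[a)] The functional $\F(E)$ includes the part of $\partial^*E$ lying on $\partial\Omega$. Thus the plus boundary condition relaxes to a boundary penalty, as the Dirichlet condition does in \cite{RZ}.
\item[b)] If $m^*=0$, all the profiles $u_E$ coincide, and Theorem \ref{thm:cost} gives $\tau\equiv0$. Hence a non-zero surface tension implies long-range order, for all $\beta$ and $\e$. We do not prove the converse.
\item[c)] The restriction on $(\beta,\e)$ in Theorem \ref{thm:wulff} enters only through $m^*>0$ and Proposition \ref{p:compact}. We do not prove that proposition in the larger regime of \cite{DLX}.
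\end{itemize}
\end{remark}

\section{Existence of $\tau$}\label{s:tau}

The cell energy behaves like a capacity.

\begin{lemma}[Properties of $T$]\label{l:T}
The quantity $T_V(A,B)$ is invariant under lattice translations and has the following properties.
\begin{enumerate}
\item[(a)] It is non-negative, symmetric in $A$ and $B$, and non-decreasing in each of them. It vanishes if $A$ or $B$ is empty.
\item[(b)] If $(V_i)$ is a partition of $V$, then
\[
\Big|T_V(A,B)-\sum_iT_{V_i}(A\cap V_i,B\cap V_i)\Big|\le2q,
\]
where $q$ is the number of edges that join different parts and are contained neither in $A$ nor in $B$.
\item[(c)] For $B\subset D$ set
\[
\I(B,D):=\log\frac{\mu_D^-(\sigma_B=-)}{\mu_D^+(\sigma_B=-)} .
\]
If $V$ contains $D$ and its neighbours, then $\E\,\I(B,D)=\beta T_V(V\setminus D,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (G3), $\E\log Z^{+-}=\E\log Z^{-+}$, which gives the symmetry. Likewise, the partition functions restricted to $\{\sigma_A=+\}$ and to $\{\sigma_A=-\}$ have the same expected logarithm. Therefore
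\[
\beta T_V(A,B)=\E\log\frac{\mu_V(\sigma_B=-\mid\sigma_A=-)}{\mu_V(\sigma_B=-\mid\sigma_A=+)} .
\]
This proves (c). By (G2) the ratio is at least one and increases with $A$, which proves (a).

Deleting an edge changes each of $\log Z^{--}$ and $\log Z^{+-}$ by at most $\beta$. The two changes are equal if the edge is contained in $A$ or in $B$. Once all edges between different parts are deleted, both partition functions factorise. This proves (b).
\end{proof}

An edge leaving $V_{\mathsf c}$ is called \emph{lateral} if its outer endpoint satisfies $|y'|_\infty\ge L/2$. There are at most $CwL^{d-2}$ lateral edges. We define
\begin{equation}\label{eq:tau}
\tau(n):=\inf\big\{t(\mathsf c)+C_0\,w/L:\ \mathsf c\text{ is a cell with normal }n\big\},
\end{equation}
where $C_0=C_0(d)$ is fixed in the next proof. Taking $L=w=2d$ and splitting $V_{\mathsf c}$ into single sites, we see that $0\le\tau\le C$. By symmetry, $\tau$ is even.

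\begin{lemma}[Polyhedral interfaces]\label{l:poly}
Let $O$ be an open box, let $P$ be a polyhedral set with $\Hd(\partial P\cap\partial O)=0$, and let $\delta>0$. Set $V_N:=NO\cap\Z^d$. Let $A_N\subset V_N\setminus NP$ and $B_N\subset V_N\cap NP$ be at distance at least $\delta N$ from $N\partial P$. Then
\[
\limsup_{N\to\infty}N^{1-d}\,T_{V_N}(A_N,B_N)\le\int_{\partial P\cap O}\tau(n_P)\,d\Hd .
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$. For each face $\Sigma$ of $P$, choose a cell with the outer normal of $\Sigma$ that attains \eqref{eq:tau} up to $\eta$. Let $L,w$ be its dimensions, and let $L_*$ be the largest of the chosen lengths.

On $N\Sigma$ consider a square grid of spacing $L+2d$, aligned with the frame of the cell. Keep the grid points that lie at distance at least $10dL_*$ from the other faces of $NP$, from the relative boundary of $N\Sigma$, and from the complement of $NO$. For each of them take a lattice translate of the cell whose centre is within $\sqrt d/2$ of the point. The resulting cells $\mathsf c_j$ are disjoint and contained in $V_N$. At most $(N/L)^{d-1}\Hd(\Sigma\cap O)$ of them belong to $\Sigma$.

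Let $V_0:=V_N\setminus\bigcup_jV_{\mathsf c_j}$ and
\[
A':=(V_0\setminus NP)\cup\bigcup_jA_{\mathsf c_j},\qquad B':=(V_0\cap NP)\cup\bigcup_jB_{\mathsf c_j}.
\]
For large $N$ we have $A_N\subset A'$ and $B_N\subset B'$. Every non-lateral edge leaving a cell is contained in $A'$ or in $B'$.

We apply Lemma \ref{l:T}(a), and then (b) with the partition of $V_N$ into the cells, $V_0\cap NP$ and $V_0\setminus NP$. The last two sets contribute zero. The edges to be counted are the lateral ones and those joining $V_0\cap NP$ to $V_0\setminus NP$. Of the latter, at most $CL^{d-2}$ per cell lie in the corridors between the cells, and $o(N^{d-1})$ lie near the discarded grid points.

Hence each cell contributes at most $L^{d-1}t(\mathsf c_j)+C_0wL^{d-2}$, for a constant $C_0$ depending only on $d$. We use this constant in \eqref{eq:tau}. Summing over the cells and letting $\eta\to0$ concludes the proof.
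\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cost}, i.\ and ii.]
Let $O:=\{|y'|_\infty<1/2,\ |y_d|<2\delta\}$, in the given frame. Lemma \ref{l:poly}, with $P\cap O=O\cap\{y_d\le0\}$, gives $\limsup_Nt(\mathsf c_{N,\delta})\le\tau(n)$. By \eqref{eq:tau}, $t(\mathsf c_{N,\delta})\ge\tau(n)-C_0\delta$. This proves i.

For ii.\ we use the classical corrugation argument; cf.\ \cite{MMR}. Let $\xi_1,\xi_2$ be linearly independent, with $n:=\xi_1+\xi_2$ of unit length. Replace the plane $\{y_d=0\}$ by a periodic zigzag surface whose faces have normals $\xi_k/|\xi_k|$, $k=1,2$. These faces have area $|\xi_k|$ per unit area of the plane. Applying Lemma \ref{l:poly}, with $\delta/2$ in place of $\delta$, and letting the period tend to zero, we get
\[
\tau(n)-C_0\delta\le\limsup_Nt(\mathsf c_{N,\delta})\le\tau(\xi_1)+\tau(\xi_2).
\]
Letting $\delta\to0$ yields subadditivity. For dependent vectors, subadditivity holds because $\tau$ is even and non-negative.
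\end{proof}

\section{The cost of a droplet}\label{s:cost}

In this section $\beta>0$ and $\e\ge0$ are arbitrary. We begin with three technical results. The first identifies the block magnetization in the pure phases.

\begin{lemma}[Pure phases]\label{l:pure}
Let $\Delta$ be a block. Then
\[
\varrho(M):=\sup_{D\supset\Delta}\E\,\mu_D^\pm\big(|\bar\sigma_\Delta\mp m^*|\big)\longrightarrow0\qquad\text{as }M\to\infty .
\]
\end{lemma}

\begin{proof}
By (G3) it suffices to consider the plus sign. By (G2), $\E\mu_D^+(\sigma_x)$ is at least $m^*$, and it tends to $m^*$ as $\dist(x,D^c)\to\infty$. Hence $m_k:=\E\mu_Q^+(\bar\sigma_Q)$, for a lattice cube $Q$ of side $k$, tends to $m^*$ as $k\to\infty$.

Tile $\Delta$ by such cubes, leaving out at most $CkM^{d-1}$ sites. By (G2) and successive conditioning, the spins in these cubes are dominated by the product of the measures $\mu_Q^+$. After averaging over $h$, the magnetizations of the cubes under this product are independent and bounded, with mean $m_k$. Therefore
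\[
\E\mu_D^+\big((\bar\sigma_\Delta-m^*)_+\big)\le m_k-m^*+Ck/M .
\]
Since $\E\mu_D^+(\bar\sigma_\Delta-m^*)\ge0$, the expected absolute value is at most twice this bound. Let $M\to\infty$ and then $k\to\infty$.
\end{proof}

For two laws $\nu,\nu'$ of spin configurations, let $\dd_Y(\nu,\nu')$ be the smallest expected value of $\sum_{x\in Y}|\sigma_x-\sigma'_x|$ over all couplings. This is a pseudometric. The next lemma is our substitute for truncation: a one-sided bound turns closeness of averages into closeness in $\dd_Y$.

\begin{lemma}[Monotone coupling]\label{l:coupling}
Let $\Delta_1,\dots,\Delta_J$ be distinct blocks contained in $D$, with union $Y$. Let $s\in\{+,-\}$ and $\pi:=\bigotimes_j\mu_{\Delta_j}^s$. For every $\omega$ and every probability measure $\nu\ll\mu_D^\omega$,
\[
\dd_Y(\nu,\pi)\le M^d\sum_{j=1}^J\big|\nu(\bar\sigma_{\Delta_j})-\pi(\bar\sigma_{\Delta_j})\big|+3M^d\sqrt{J\Ent(\nu|\mu_D^\omega)} .
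\]
\end{lemma}

\begin{proof}
Let $s=+$; the other case is symmetric. We sample $\sigma\sim\nu$ and $\xi\sim\pi$ one block at a time. Let $\nu_j$ and $\mu_j$ be the conditional laws of $\sigma_{\Delta_j}$, under $\nu$ and $\mu_D^\omega$ respectively, given the values of $\sigma$ on the previous blocks.

By (G2), $\mu_j$ is dominated by $\mu_{\Delta_j}^+$. We can therefore sample $\sigma_{\Delta_j}\sim\nu_j$ and $\xi_{\Delta_j}\sim\mu_{\Delta_j}^+$ so that $\sigma\le\xi$ on $\Delta_j$, except with probability $\|\nu_j-\mu_j\|_{\rm TV}$. By Pinsker's inequality, the Cauchy--Schwarz inequality and the chain rule for entropy, the expected number of exceptional blocks is at most $\sqrt{J\Ent(\nu|\mu_D^\omega)/2}$.

On a non-exceptional block, $|\sigma_x-\xi_x|=\xi_x-\sigma_x$. On an exceptional one, $|\sigma_x-\xi_x|\le\xi_x-\sigma_x+4$. It remains to sum and take expectations.
\end{proof}

\begin{lemma}[Fundamental estimate]\label{l:fund}
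Let $R_j$ be finitely many closed boxes, with signs $s_j$ and numbers $\delta_j,\theta_j>0$. Set $U_j:=\{0<\dist(\cdot,R_j)<\delta_j\}$. Assume that the sets $\overline{R_j\cup U_j}$ are pairwise disjoint, and contained in $\Omega$ whenever $s_j=-$. Define
\[
A:=\Lambda_N\cap\bigcup_{s_j=+}NR_j,\qquad B:=\Lambda_N\cap\bigcup_{s_j=-}NR_j,\qquad D:=\Lambda_N\setminus A .
\]
Let $\mathcal E_N$ be events on which $\int_{U_j\cap\Omega}|\M_N-s_jm^*|\le\theta_j$ for all $j$. Then for every $a>0$, w.h.p.,
\[
\log\mu_N(\mathcal E_N)\le\max\Big\{-aN^{d-1},\ -\I(B,D)+C\beta N^{d-1}\sum_j\frac{\theta_j}{\delta_j}\Big\}.
\]
\end{lemma}

\begin{proof}
We may restrict to those $h$ for which $\mu_N(\mathcal E_N)\ge e^{-aN^{d-1}}$. Then $\nu:=\mu_N(\cdot\mid\mathcal E_N)$ satisfies $\Ent(\nu|\mu_N)\le aN^{d-1}$. We compare $\nu$ with the two measures
\[
\nu^+:=\mu_N(\cdot\mid\sigma_A=+)=\mu_D^+,\qquad \nu^-:=\mu_D^-(\cdot\mid\sigma_B=-)=\mu_{D\setminus B}^- .
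\]

\smallskip
\textbf{Step 1:} \emph{Closeness in the mean.}

Fix $j$, and put $s:=s_j$ and $X:=\Lambda_N\cap NU_j$. Consider the $J$ blocks with $\widehat\Delta\subset U_j\cap\Omega$. Their union $Y$ is contained in $X$, and $|X\setminus Y|=o(N^d)$. By Lemma \ref{l:pure} and Markov's inequality, w.h.p.
\[
M^d\sum_\Delta\Big(\big|\mu_\Delta^s(\bar\sigma_\Delta)-sm^*\big|+\big|\nu^s(\bar\sigma_\Delta)-sm^*\big|\Big)\le\tfrac14\theta_jN^d .
\]
The assumption on $\mathcal E_N$ gives $M^d\sum_\Delta|\nu(\bar\sigma_\Delta)-sm^*|\le\theta_jN^d$.

We apply Lemma \ref{l:coupling} to $\nu$ and to $\nu^s$, with the same $\pi$. For $\nu^s$ the entropy term vanishes. For $\nu$ it is $O(N^{d-1/4})$, because $JM^d=O(N^d)$ and $M^d\le N^{1/2}$. By the triangle inequality, w.h.p.
\begin{equation}\label{eq:close}
\dd_X(\nu,\nu^{s_j})\le2\theta_jN^d .
\end{equation}

\smallskip
\textbf{Step 2:} \emph{Choice of a layer.}

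For integers $1\le k\le\delta_jN-1$, the layers
\[
S_{j,k}:=\{x\in\Lambda_N:k\le\dist(x,NR_j)<k+1\}
\]
are disjoint subsets of $X$. By \eqref{eq:close} there is $k_j$, depending on $h$, such that
\[
\dd_{S_{j,k_j}}(\nu,\nu^{s_j})\le4\theta_j\delta_j^{-1}N^{d-1}.
\]
Set $D_j:=\{x\in\Lambda_N:\dist(x,NR_j)<k_j\}$ and
\[
\phi_j(\omega):=\log\mu_{D_j}^\omega\big(\sigma_{\Lambda_N\cap NR_j}=s_j\big).
\]
This function depends only on the spins in $S_{j,k_j}$ and on spins outside $\Lambda_N$. The latter are involved only if $s_j=+$, and then they equal $+1$ under both $\nu$ and $\nu^+$.

Changing one boundary spin changes the Hamiltonian by at most $4d$, and hence $\phi_j$ by at most $8d\beta$. Consequently
\begin{equation}\label{eq:phi}
\nu(\phi_j)\ge\nu^{s_j}(\phi_j)-C\beta\,\theta_j\delta_j^{-1}N^{d-1}.
\end{equation}

\smallskip
\textbf{Step 3:} \emph{Gluing.}

Let $\phi^\pm:=\sum_{s_j=\pm}\phi_j$. For large $N$ the sets $D_j$ are mutually non-adjacent. By (G1), the bound $\mu_N\ge\mu_N(\mathcal E_N)\,\nu$ and Jensen's inequality,
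\begin{equation}\label{eq:jensen}
\log\mu_N(\sigma_A=+,\,\sigma_B=-)=\log\mu_N\big(e^{\phi^++\phi^-}\big)\ge\log\mu_N(\mathcal E_N)+\nu(\phi^++\phi^-).
\end{equation}
Under $\nu^+$, the spins outside $\bigcup_{s_j=+}D_j$ have density $e^{\phi^+}/\mu_N(\sigma_A=+)$ with respect to their law under $\mu_N$. Relative entropy is non-negative, so
\[
\nu^+(\phi^+)\ge\log\mu_N(\sigma_A=+).
\]
The sets $D_j$ with $s_j=-$ are contained in $D$. The same argument, with $\mu_D^-$ in place of $\mu_N$, gives
\[
\nu^-(\phi^-)\ge\log\mu_D^-(\sigma_B=-).
\]
We insert these two bounds and \eqref{eq:phi} in \eqref{eq:jensen}. The claim follows because $\mu_N(\sigma_B=-\mid\sigma_A=+)=\mu_D^+(\sigma_B=-)$.
\end{proof}

We can now estimate the probability of a droplet from both sides. For $\mathcal U\subset L^1(\Omega)$ write
\[
f_N(\mathcal U):=N^{1-d}\log\mu_N(\M_N\in\mathcal U),
\]
and let $\mathbb B(u,\rho)$ be the open ball of $L^1(\Omega)$ with centre $u$ and radius $\rho$. We start with the lower bound, which corresponds to the construction of a recovery sequence.

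\begin{proposition}\label{p:lower}
Let $E\subset\Omega$ have finite perimeter and let $\rho,\eta>0$. Then w.h.p.
\[
f_N(\mathbb B(u_E,\rho))\ge-\beta\F(E)-\eta .
\]
\end{proposition}

\begin{proof}
By (P2) we may assume that $E=P\subset\subset\Omega$ is polyhedral. For $0<\delta<\dist(P,\partial\Omega)$ set
\[
D:=\{x\in\Z^d:\dist(x/N,P)<\delta\},\qquad B:=\{x\in\Z^d:\dist(x/N,P^c)\ge\delta\},
\]
and consider the events
\begin{align*}
\mathcal A&:=\Big\{M^d\sum_{\Delta\subset\Lambda_N\setminus D}|\bar\sigma_\Delta-m^*|\le\delta N^d\Big\},\\
\mathcal B&:=\Big\{M^d\sum_{\Delta\subset B}|\bar\sigma_\Delta+m^*|\le\delta N^d\Big\}.
\end{align*}
If $\delta$ is small and $N$ is large, then $\M_N\in\mathbb B(u_P,\rho)$ on $\mathcal A\cap\mathcal B$. By Lemma \ref{l:pure}, w.h.p.\ $\mu_N(\mathcal A)\ge1/2$ and $\mu_D^-(\mathcal B)\ge1/2$.

For any $\omega$, the density $g$ of $\mu_D^\omega$ with respect to $\mu_D^-$, as measures on $\{\pm1\}^D$, is an increasing function. By (G2), the ratio
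\[
\frac{\mu_D^\omega(\sigma_B=b)}{\mu_D^-(\sigma_B=b)}=\mu_D^-(g\mid\sigma_B=b)
\]
is therefore smallest at $b\equiv-1$. Using (G2) again, we obtain
\[
\mu_D^\omega(\mathcal B)\ge\mu_D^-(\mathcal B)\,\frac{\mu_D^\omega(\sigma_B=-)}{\mu_D^-(\sigma_B=-)}\ge\mu_D^-(\mathcal B)\,e^{-\I(B,D)} .
\]
Since $\mathcal A$ is determined off $D$, it follows that w.h.p.\ $\mu_N(\mathcal A\cap\mathcal B)\ge\frac14e^{-\I(B,D)}$. Finally, Lemmas \ref{l:self}, \ref{l:T}(c) and \ref{l:poly}, with a box $O\supset\overline\Omega$, give $\limsup_NN^{1-d}\I(B,D)\le\beta\F(P)$ almost surely.
\end{proof}

The upper bound is obtained by blow-up. The non-negativity of $T$ lets us discard everything outside the blow-up cubes.

\begin{proposition}\label{p:upper}
Let $E\subset\Omega$ have finite perimeter and let $\eta>0$. There is $\rho>0$ such that w.h.p.
\[
f_N(\mathbb B(u_E,\rho))\le-\beta\F(E)+\eta .
\]
\end{proposition}

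\begin{proof}
We may assume $|E|>0$. Fix $\delta\in(0,1/16)$, take the cubes of Lemma \ref{l:cover}, and set $\rho:=\delta^2\min_ir_i^d$.

\smallskip
\textbf{Step 1:} \emph{Reduction to the cell energy.}

In the coordinates $(y',y_d)$ adapted to $Q_i$, with last axis $n_i$, let
\[
R_i^\pm:=\big\{|y'|_\infty\le(\tfrac12-2\delta)r_i,\ \ 2\delta r_i\le\pm y_d\le6\delta r_i\big\}.
\]
Give this box the sign $\pm$, and let $U_i^\pm$ be its collar of width $\delta r_i$, as in Lemma \ref{l:fund}. The closure of $R_i^\pm\cup U_i^\pm$ is contained in $Q_i\cap\{\pm y_d\ge\delta r_i\}$. Hence the geometric assumptions of that lemma hold. If $\M_N\in\mathbb B(u_E,\rho)$, then
\[
\int_{U_i^\pm\cap\Omega}|\M_N\mp m^*|\le\rho+2\delta^2r_i^d\le3\delta^2r_i^d .
\]
We apply Lemma \ref{l:fund} with $a:=\beta\F(E)+1$, and then Lemmas \ref{l:self} and \ref{l:T}(c). W.h.p., either $f_N(\mathbb B(u_E,\rho))\le-a$, or
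\begin{equation}\label{eq:up}
f_N(\mathbb B(u_E,\rho))\le-\beta N^{1-d}\,T_V(V\setminus D,B)+C\beta\delta\Per(E)+\delta .
\end{equation}
Here $V$ is a lattice box containing $\Lambda_N$, the sites of all the $NQ_i$, and their neighbours.

\smallskip
\textbf{Step 2:} \emph{Localisation.}

Let $\mathsf c_i$ be the cell centred at $Nx_i$, with the frame of $Q_i$, length $L_i:=(1-4\delta)r_iN$ and width $w_i:=2\delta r_iN$. Then $A_{\mathsf c_i}\subset V\setminus D$ and $B_{\mathsf c_i}\subset B$. Every non-lateral edge leaving $V_{\mathsf c_i}$ has both endpoints in $NR_i^+$ or both in $NR_i^-$. It is thus contained in $V\setminus D$ or in $B$.

We split $V$ into the sets $V_{\mathsf c_i}$ and their complement. By Lemma \ref{l:T}(a),(b) and \eqref{eq:tau},
\begin{align*}
T_V(V\setminus D,B)&\ge\sum_i\big(L_i^{d-1}t(\mathsf c_i)-Cw_iL_i^{d-2}\big)\\
&\ge N^{d-1}\sum_ir_i^{d-1}\big(\tau(n_i)-C\delta\big)\ge N^{d-1}\big(\F(E)-\delta-C\delta\Per(E)\big).
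\end{align*}
Inserting this in \eqref{eq:up} and choosing $\delta$ small proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cost}, iii.]
Let $\mathscr U$ be the countable family of balls with rational radii and centres in a fixed countable dense subset of $L^1(\Omega)$. By Lemma \ref{l:self}, on one event of full probability we have $f_N(\mathcal U)-\E f_N(\mathcal U)\to0$ for all $\mathcal U\in\mathscr U$. We disregard here those $N$ for which $\{\M_N\in\mathcal U\}$ is empty, since then $f_N(\mathcal U)=-\infty$ for every $h$.

It follows that a bound on $f_N(\mathcal U)$ which holds w.h.p.\ also holds for $\E f_N(\mathcal U)$, up to $o(1)$. It therefore holds asymptotically on this one event. For every $E$ and $\rho$ there are $\mathcal U\in\mathscr U$ and $\rho'>0$ with $\mathbb B(u_E,\rho')\subset\mathcal U\subset\mathbb B(u_E,\rho)$. Propositions \ref{p:lower} and \ref{p:upper} now give the assertion for all $E$ simultaneously.
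\end{proof}

\section{Compactness and the Wulff construction}\label{s:wulff}

To prove Theorem \ref{thm:wulff} we must exclude profiles that are not of the form $u_E$. Set $K:=\lfloor M^{1/2}\rfloor$.

Call two edges \emph{adjacent} if they belong to a common unit square. The \emph{contours} of a configuration $\sigma$, equal to $+1$ off $\Lambda_N$, are the connected components of the set of edges $\{x,y\}$ with $\sigma_x\ne\sigma_y$. A contour $\gamma$ has an even number of edges in each unit square. Hence $\gamma=\partial G_\gamma$ for a unique finite set $G_\gamma$, whose $\ell^\infty$-diameter is at most $|\gamma|$, and
\[
\sigma=\prod_\gamma(1-2\chi_{G_\gamma}).
\]
Every site outside $\Lambda_N$ is joined to infinity by a half-line avoiding $\Lambda_N$, by convexity. Therefore $G_\gamma\subset\Lambda_N$.

A contour is \emph{large} if it has at least $K$ edges. Let $G(\sigma)$ be the symmetric difference of the sets $G_\gamma$ over all large contours, so that $\partial G(\sigma)$ is the union of these contours. Along a path of constant spin, every $\chi_{G_\gamma}$ is constant. If the path has $\ell^\infty$-diameter greater than $K$, it cannot lie in $G_\gamma$ for a contour that is not large. Thus
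\begin{equation}\label{eq:label}
\sigma=1-2\chi_{G(\sigma)}\ \text{ on every path of constant spin and $\ell^\infty$-diameter greater than }K.
\end{equation}
Let $\mathscr G_\ell$ be the family of sets $G\subset\Lambda_N$ such that $|\partial G|=\ell$ and every component of $\partial G$ has at least $K$ edges.

\begin{lemma}[Peierls estimate]\label{l:peierls}
There are $\beta_0,\e_0>0$, depending only on $d$, such that for $\beta\ge\beta_0$, $\e\le\e_0$ and $a>0$, w.h.p.
\[
\mu_N\big(|\partial G(\sigma)|>aN^{d-1}\big)\le2e^{-\beta aN^{d-1}/2}.
\]
\end{lemma}

\begin{proof}
Let $Z(h)$ be the partition function of $\mu_N$. Let $h^G$ be the field with its signs reversed on $G$, and put $X_G:=\beta^{-1}\log Z(h^G)$. If $G(\sigma)=G\in\mathscr G_\ell$, then reversing both $\sigma$ and $h$ on $G$ lowers the energy by exactly $2\ell$. Hence
\begin{equation}\label{eq:flip}
\mu_N(G(\sigma)=G)\le\exp\big(-2\beta\ell+\beta(X_G-X_\emptyset)\big).
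\end{equation}
We claim that w.h.p.\ $X_G-X_\emptyset\le\ell$ for all $\ell\ge K$ and all $G\in\mathscr G_\ell$. This is trivial if $\e=0$, so let $\e>0$.

Given the field off $G\triangle G'$, the difference $X_G-X_{G'}$ is an odd function of the remaining variables, and it is $2\e$-Lipschitz in each of them. So, as in \cite{DZ}, \eqref{eq:conc} yields
\[
\P(|X_G-X_{G'}|\ge t)\le2\exp\big(-t^2/(8\e^2|G\triangle G'|)\big).
\]
Let $G_k$ be the approximations of $G$ given by Lemma \ref{l:count}, and set $t_k:=2^{-k/4}\ell/7$, so that $\sum_kt_k\le\ell$. By that lemma, the probability that $|X_{G_k}-X_{G_{k+1}}|\ge t_k$ for some $G\in\mathscr G_\ell$ is at most
\[
2\exp\big((C-c\e^{-2})\,\ell\,2^{-3k/2}\big).
\]
Only the indices with $2^{k(d-1)}\le C\ell$ matter, and for them $\ell2^{-3k/2}\ge c\ell^{1/4}$. If $\e_0$ is small, the last bound is thus at most $2\exp(-c\ell^{1/4})$. Its sum over these $k$ and over $\ell\ge K$ tends to zero. The claim follows by telescoping.

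Lemma \ref{l:count} with $k=0$ also gives $|\mathscr G_\ell|\le e^{C\ell}$. By \eqref{eq:flip}, w.h.p.\ $\mu_N(|\partial G(\sigma)|=\ell)\le e^{(C-\beta)\ell}$ for all $\ell\ge1$. It remains to take $\beta_0$ large and sum over $\ell>aN^{d-1}$.
\end{proof}

By (P1), the set $\mathcal K_a:=\{u_E:E\subset\Omega,\ \Per(E)\le a\}$ is compact in $L^1(\Omega)$.

\begin{proposition}[Compactness]\label{p:compact}
Let $\beta\ge\beta_0$ and $\e\le\e_0$. Almost surely, for all rational $a,\rho>0$,
\[
\limsup_{N\to\infty}N^{1-d}\log\mu_N\big(\dist(\M_N,\mathcal K_a)>\rho\big)\le-\beta a/2 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:self}, it suffices to prove w.h.p.\ that the probability in question is at most $3e^{-\beta aN^{d-1}/2}$. Fix $\eta>0$ and consider the $J$ blocks with $\widehat\Delta\subset\Omega$.

Let $\mathcal C_\Delta^\pm$ be the event that every path of $\mp$ spins in $\Delta$ has $\ell^\infty$-diameter at most $K$. Call $\Delta$ \emph{bad} if, for one of the two signs, $\mathcal C_\Delta^\pm$ occurs and $|\bar\sigma_\Delta\mp m^*|>2\eta$. Badness depends only on the spins in $\Delta$.

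\smallskip
\textbf{Step 1:} \emph{One block.}

We show that, for large $N$ and every $\omega$,
\begin{equation}\label{eq:bad}
\mu_\Delta^\omega(\Delta\text{ is bad})\le p_\Delta:=\sum_\pm\mu_\Delta^\pm\big(|\bar\sigma_\Delta\mp m^*|>\eta\big).
\end{equation}
By symmetry we treat only the plus sign. By (G2),
\[
\mu_\Delta^\omega(\bar\sigma_\Delta>m^*+2\eta)\le\mu_\Delta^+(\bar\sigma_\Delta>m^*+\eta).
\]
For the opposite deviation, remove from $\Delta$ its inner boundary, the minus sites joined to that boundary by minus paths in $\Delta$, and the neighbours of these minus sites. Call the remainder $\mathcal D$. The event $\{\mathcal D=D_0\}$ is determined by the spins off $D_0$, and on it all sites adjacent to $D_0$ carry $+1$. Given this event, the spins in $D_0$ have law $\mu_{D_0}^+$, which dominates the marginal of $\mu_\Delta^+$.

On $\mathcal C_\Delta^+$, the set $\mathcal D$ contains the set $\Delta^\circ$ of sites at $\ell^\infty$-distance greater than $K+2$ from $\Delta^c$. Since $K=o(M)$, we have $|\Delta\setminus\Delta^\circ|\le\eta M^d/2$ for large $N$. Therefore
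\begin{align*}
\mu_\Delta^\omega\big(\mathcal C_\Delta^+,\ \bar\sigma_\Delta<m^*-2\eta\big)
&\le\mu_\Delta^+\Big(M^{-d}\sum_{x\in\Delta^\circ}\sigma_x<m^*-\tfrac32\eta\Big)\\
&\le\mu_\Delta^+(\bar\sigma_\Delta<m^*-\eta).
\end{align*}
This proves \eqref{eq:bad}.

\smallskip
\textbf{Step 2:} \emph{Bad blocks are rare.}

Let $J_{\rm bad}$ be the number of bad blocks. By \eqref{eq:bad} and successive conditioning, $\mu_N(e^{J_{\rm bad}})\le\prod_\Delta(1+2p_\Delta)$. The variables $p_\Delta$ are independent, and $\E p_\Delta\le2\varrho(M)/\eta\to0$. Hence $\E\mu_N(J_{\rm bad}>\eta J)\le e^{-\eta J/2}$ for large $N$, and w.h.p.
\[
\mu_N(J_{\rm bad}>\eta J)\le e^{-\eta J/4}.
\]
Since $J\ge c|\Omega|N^{d-1/2}$ for large $N$, this is eventually smaller than $e^{-\beta aN^{d-1}/2}$.

\smallskip
\textbf{Step 3:} \emph{Conclusion.}

Suppose that $G:=G(\sigma)$ satisfies $|\partial G|\le aN^{d-1}$ and that $J_{\rm bad}\le\eta J$. By (P1), the set $E:=\widehat G\cap\Omega$ has perimeter at most $a$.

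The cubes $\widehat\Delta$ for which $\Delta$ contains an edge of $\partial G$ have total volume at most $aN^{d-1}(M/N)^d\le aN^{-1/2}$. On any other block, $1-2\chi_G$ has a constant sign $\pm$, and $\mathcal C_\Delta^\pm$ occurs by \eqref{eq:label}. If such a block is not bad, then $|\M_N-u_E|\le2\eta$ on $\widehat\Delta$. Thus
\[
\|\M_N-u_E\|_{L^1(\Omega)}\le4\eta|\Omega|+o(1),
\]
which is less than $\rho$ if $\eta$ is small. The claim follows from Step 2 and Lemma \ref{l:peierls}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wulff}]
By \cite{BK}, or \cite[Theorem 1.1]{DZ}, for $d\ge3$ we have $m^*>0$ whenever $\beta$ is large and $\e$ is small. We adjust $\beta_0$ and $\e_0$ accordingly, so that $u_E$ determines $E$. We fix $h$ in the event of full probability on which Theorem \ref{thm:cost} and Proposition \ref{p:compact} hold.

\smallskip
\textbf{Step 1:} \emph{Coercivity.}

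If $a<\Per(E)<\infty$, then $u_E$ is at positive distance from $\mathcal K_a$. Comparing Theorem \ref{thm:cost} with Proposition \ref{p:compact} gives $\F(E)\ge a/2$ for every such rational $a$. Hence $\F(E)\ge\Per(E)/2$. Choosing for $E$ a thin box orthogonal to $n$, and letting its thickness vanish, we get $\tau(n)\ge1/2$. In particular, by (P1), the sublevel sets of $I$ are compact.

\smallskip
\textbf{Step 2:} \emph{Proof of i.}

The lower bound for open sets follows from Theorem \ref{thm:cost}. Let $\mathcal C\subset L^1(\Omega)$ be closed. Take a real number $\lambda<\inf_{\mathcal C}I$ and a rational $a>0$ with $\beta a/2>\lambda$.

By Theorem \ref{thm:cost}, each point of $\mathcal K_a$ is the centre of a ball $\mathcal U$ that either misses $\mathcal C$ or satisfies $\limsup_Nf_N(\mathcal U)\le-\lambda$. Finitely many of these balls cover a neighbourhood of $\mathcal K_a$. Together with Proposition \ref{p:compact}, this gives $\limsup_Nf_N(\mathcal C)\le-\lambda$.

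\smallskip
\textbf{Step 3:} \emph{Proof of ii.}

Let $\langle u\rangle$ be the average of $u$ over $\Omega$. Then $\bar\sigma_{\Lambda_N}-\langle\M_N\rangle\to0$ uniformly in $\sigma$, and $\langle u_E\rangle\le m$ if and only if $|E|\ge v$. For $\eta>0$ and large $N$ we have
\[
\{\langle\M_N\rangle<m-\eta\}\subset\{\bar\sigma_{\Lambda_N}\le m\}\subset\{\langle\M_N\rangle\le m+\eta\}.
\]
For $v'$ close to $v$, a translate of $W_{v'}$ still fits in $\Omega$, and $\F(W_{v'})=(v'/v)^{(d-1)/d}\F(W_v)$. The first assertion follows from i.\ and (P3) by letting $\eta\to0$.

For the second one, let $\mathcal C_\eta$ be the closed set of those $u$ with $\langle u\rangle\le m+\eta$ whose distance from all the profiles $u_{y+W_v}$, $y+W_v\subset\overline\Omega$, is at least $\rho$. Since $I$ has compact sublevel sets, $\inf_{\mathcal C_\eta}I\to\inf_{\mathcal C_0}I$ as $\eta\to0$. The last infimum is either infinite or attained. By the equality case in (P3), it is strictly larger than $\beta\F(W_v)$. The upper bound in i., applied to $\mathcal C_\eta$ with $\eta$ small, and the first assertion conclude the proof.
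\end{proof}

\appendix

\section{Counting families of large contours}

The following lemma is a version, for many contours, of the coarse graining in \cite{Ch,FFS}.

\begin{lemma}\label{l:count}
Let $N$ be large and $\ell\ge K$. For $G\in\mathscr G_\ell$ and $k\ge0$, let $G_k$ be the union of the dyadic lattice cubes of side $2^k$ in which $G$ has density greater than $1/2$. Then:
\begin{enumerate}
\item[(a)] $G_0=G$ and $|G_k\triangle G_{k+1}|\le C2^k\ell$;
\item[(b)] $G_k=\emptyset$ if $2^{k(d-1)}>C\ell$;
\item[(c)] as $G$ ranges over $\mathscr G_\ell$, the pair $(G_k,G_{k+1})$ takes at most $\exp(C\ell2^{-3k/2})$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
In a lattice cube $Q$ of side $2^k$, the discrete $\ell^1$-Poincar\'e inequality bounds $\min\{|G\cap Q|,|Q\setminus G|\}$ by $C2^k$ times the number of edges of $\partial G$ contained in $Q$. Summing over $Q$ gives $|G\triangle G_k|\le C2^k\ell$, and hence (a).

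It follows that $G_k\triangle G_{k+1}$ consists of $q\le q_k:=C\ell2^{-k(d-1)}$ dyadic cubes of side $2^k$. It is empty when $q_k<1$. Since $G_k=\emptyset$ for all large $k$, this proves (b).

We now count the possible sets $G_k\triangle G_{k+1}$. The dyadic parent of each of its $q$ cubes contains an edge of $\partial G$, for otherwise $G_k$ and $G_{k+1}$ would agree on it. For each cube, choose such an edge and mark its lexicographically smaller endpoint. The set $\partial G$ has at most $\ell/K$ components. Each component $\gamma$ is traversed by a walk through adjacent edges with at most $2|\gamma|$ steps. List the marks component by component, in the order of these walks.

The set $G_k\triangle G_{k+1}$ is then determined by $q$ and the following data.
\begin{itemize}
\item The entries of the list that start a new component, and the position of each cube in its parent. There are at most $2^{(d+1)q}$ choices.
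\item The locations of the starting marks. There are at most $\min\{q,\ell/K\}$ of them, each with at most $N^{2d}$ choices.
\item The increments between the other marks and their predecessors. Their $\ell^1$-norms add up to at most $C\ell$, which leaves at most $(C(1+\ell/q))^{dq}$ choices.
\end{itemize}
These bounds increase with $q$. The logarithm of the number of possibilities is therefore at most
\[
C(k+1)\,\ell\,2^{-k(d-1)}+C\,q_k^{3/4}(\ell/K)^{1/4}\log N\le C\ell\,2^{-3k/2},
\]
because $d\ge3$ and $K^{1/4}\ge\log N$ for large $N$. The pair $(G_k,G_{k+1})$ is determined by the sets $G_j\triangle G_{j+1}$ with $j\ge k$. Summing the last bound over these $j$ proves (c).
\end{proof}

\end{document}
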